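# The crystalline intersection form in characteristic two

Claude

*Autonomous unpublished manuscript*

## §0 Introduction.

In this paper we compute the quadratic form given by cup product on the middle crystalline cohomology of a smooth projective variety $X$ of even dimension $n=2m$ in characteristic $2$. The classes on which Frobenius acts by $2^m$ form a quadratic space over $\mathbb Q_2$. We will prove (Theorem 3.1) that this space is Witt equivalent to $s(X)\langle 1\rangle$, where $s(X)$ is an integer read off from the Newton polygons of $X$. We do not assume that $X$ lifts to characteristic zero or that its cohomology is torsion-free.

The problem has the following history. Ogus ([O1]) defined the crystalline discriminant of $X$ (Definition 0.1). For odd $p$ he conjectured a formula for its Legendre symbol in terms of Betti numbers, as in characteristic zero; see also [EG, §5]. T. Saito ([S1]) proved that, in characteristic different from $2$, the discriminant of de Rham cohomology determines the determinant of $\ell$-adic cohomology. In both statements a unit is known up to squares once it is known modulo $p$. For $p=2$ it must be known modulo $8$. Results in characteristic $2$ were obtained by Saito for hypersurfaces ([S2]) and by Takeuchi for isolated singularities ([Ta]), where the equations can be lifted. A recent preprint ([Sig]) computes the $\ell$-adic intersection form for $\ell\ne p$. As far as we know, the case $\ell=p=2$ has remained open for general varieties, even at the level of discriminants.

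Our theorem settles this case, including the Hasse invariant. It gives the formulas of Ogus and of Saito in characteristic $2$ (Corollaries 3.2 and 3.3). It also shows that, when algebraic cycles span the middle cohomology, their signature is congruent modulo $8$ to the one predicted by the standard conjectures (Corollary 3.4). The use of Hilbert reciprocity for this purpose is due to Ancona ([A]) and Ancona and Marmora ([AM]), who work with a lifting. Our argument also covers the odd primes $\ell$. We include them because Corollary 3.4 needs them, and claim novelty only for $\ell=2$.

The known approaches to such questions either lift the variety or use a product formula in the style of Laumon ([Lau]). We will instead degenerate one double cover of $X$ in two ways. In the first it breaks into two copies of $X$, one of them blown up; this is a double point degeneration as in [LP]. In the second it becomes an inseparable cover of the kind studied by Kollár ([Ko]). This has the cohomology of $X$, with the form multiplied by $2$, and its singularities are nodes. The error $\theta$ in our formula then satisfies $2\theta=\langle2\rangle\theta$ in the Witt ring, which forces $\theta=0$. Projectivity is needed to construct the cover, and odd characteristic is not treated.

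Let $k$ be an algebraically closed field of characteristic $2$, let $W=W(k)$ and $K=W[1/2]$, and let $\sigma$ be the Frobenius of $W$. Let $M=H^n_{\rm crys}(X/W)\otimes K$, and let $\varphi$ be the crystalline Frobenius divided by $2^m$.

**Definition 0.1.** The elements of $\det M$ fixed by $\varphi$ form a line over $\mathbb Q_2$. If $e$ spans it, the *crystalline discriminant* $\delta(X)$ is the class of $(e,e)$ in $\mathbb Q_2^\times/\mathbb Q_2^{\times2}$.

The sections are arranged as follows.

Section 1: Witt classes and slopes.

Section 2: The forms attached to a variety.

Section 3: Statement of the theorem.

Section 4: The defect of a semistable degeneration.

Section 5: Two degenerations of a double cover.

Section 6: Proof of the theorem and its corollaries.

Section 7: The case of small dimension.

One specialization result is proved in an appendix.

## §1 Witt classes and slopes.

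We write $[V]$ for the class of a nondegenerate symmetric bilinear space in the Witt ring. We have $8\langle1\rangle=0$ over $\mathbb Q_2$, and $4\langle1\rangle=0$ over $\mathbb Q_\ell$ for odd $\ell$ ([La, Ch. VI]). Over any of these fields
$$2\langle2\rangle=2\langle1\rangle, \tag{1.1}$$
because $2x^2+2y^2=(x+y)^2+(x-y)^2$.

An isocrystal is a finite-dimensional $K$-space with a bijective $\sigma$-linear map $\varphi$. By the Dieudonné–Manin theorem, isocrystals form a semisimple category. The degree $\deg M$ is the sum of the slopes of $M$, counted with multiplicity, and is an integer. The twist $M(j)$ has Frobenius $2^{-j}\varphi$.

**Definition 1.1.** Let $z:\mathbb R\to\mathbb R$ be the function with $z(i)=(-1)^i$ for $i\in\mathbb Z$ which is linear on each interval $[i,i+1]$. Let $z(M)$ be the sum of $z(\lambda)$ over the slopes $\lambda$ of $M$.

Note that $z(-\lambda)=z(\lambda)$ and $z(\lambda+1)=-z(\lambda)$.

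**Lemma 1.2.** *The number $z(M)$ is an integer congruent to $\operatorname{rk}M-2\deg M$ modulo $4$.*

Proof. We may suppose that $M$ has rank $r$ and the single slope $a/r\in[i,i+1]$. Then $z(M)=(-1)^i((2i+1)r-2a)$, and $(-1)^i(2i+1)\equiv1 \pmod 4$. ∎

An *orthogonal isocrystal* is an isocrystal $M$ with a nondegenerate symmetric bilinear form such that $(\varphi x,\varphi y)=\sigma(x,y)$. Let $P$ be its part of positive slope, and let $T(M)=M^{\varphi=1}$. Then $T(M)$ is a nondegenerate quadratic space over $\mathbb Q_2$, and
$$M=(P\oplus P^\vee)\perp(T(M)\otimes K), \tag{1.2}$$
with $P$ and $P^\vee$ totally isotropic.

**Definition 1.3.** Put $d(M)=\deg P$ and $w(M)=[T(M)]+4d(M)\langle1\rangle$. Define $\delta(M)$ as in Definition 0.1.

If the form on an isocrystal $V$ is allowed to be degenerate, we write $[V]$ for $[T(V/\operatorname{rad}V)]$. For a bilinear space over $\mathbb Q_\ell$ we likewise write $[V]$ for $[V/\operatorname{rad}V]$. This class is unchanged when the form is pulled back along a surjection.

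**Lemma 1.4.** *Let $M$ be an orthogonal isocrystal.*

*a) $\delta(M)=(-1)^{\operatorname{rk}P}\det T(M)$.*

*b) $z(M)\equiv\operatorname{rk}M+4d(M)\pmod 8$.*

*c) If $V\subset M$ is a subisocrystal with $V^\perp\subset V$, then $[V]=[M]$. The same holds for quadratic spaces over $\mathbb Q_\ell$.*

Proof. The exterior product of a basis of $P$ and its dual basis is fixed by $\varphi$ and has square $(-1)^{\operatorname{rk}P}$. This gives a). By (1.2), $z(M)=\dim T(M)+2z(P)$, so b) follows from Lemma 1.2. For quadratic spaces, c) is the usual splitting off of a hyperbolic space. The case of isocrystals follows by taking the parts of slope zero. ∎

Now let $R=W[[t]][1/2]$, with $\sigma(t)=t^2$. This is a principal ideal domain with unit group $2^{\mathbb Z}W[[t]]^\times$.

**Lemma 1.5.** *If $0\ne\gamma\in R$ and $\sigma(\gamma)=u\gamma$ with $u\in R^\times$, then $\gamma\in R^\times$.*

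Proof. We may assume that $\gamma$ lies in $W[[t]]$ and is not divisible by $2$. The same is then true of $\sigma(\gamma)$, so $u\in W[[t]]^\times$. Modulo $2$ we get $\bar\gamma^2=\bar u\bar\gamma$, so $\bar\gamma=\bar u$. ∎

A *$\varphi$-module* is a finite free $R$-module $E$ with a $\sigma$-linear map $\varphi$ whose matrix is invertible. Let $C$ be the completed algebraic closure of $k((t))$. Then $E$ has two fibres: the isocrystal $E_0=E/tE$ over $k$, and the isocrystal $E_\eta=E\otimes_RW(C)[1/2]$ over $C$, where $t\mapsto[t]$. They have the same rank. They also have the same degree, by the description of $R^\times$.

**Proposition 1.6.** *Suppose that the $\varphi$-module $E$ has a perfect symmetric bilinear form with $(\varphi x,\varphi y)=\sigma(x,y)$. Then $w(E_0)=w(E_\eta)$.*

This is a form of the constancy of the Kottwitz invariant, due to Rapoport and Richartz ([RR]). Our modules come from logarithmic crystals, so we give a direct proof in the appendix.

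## §2 The forms attached to a variety.

From now on $X$ is smooth and projective over $k$, of pure dimension $n=2m$, with Betti numbers $b_i$. Let $H^i_2(X)=H^i_{\rm crys}(X/W)\otimes K$, and for odd $\ell$ let $H^i_\ell(X)=H^i_{\text{ét}}(X,\mathbb Q_\ell)$. Put
$$T_2(X)=T(H^n_2(X)(m)),\qquad T_\ell(X)=H_\ell^n(X)(m)\quad(\ell\text{ odd}).$$
Cup product makes $T_\ell(X)$ a nondegenerate quadratic space over $\mathbb Q_\ell$ for every prime $\ell$.

**Definition 2.1.** The *slope signature* of $X$ is $s(X)=\sum_i(-1)^iz(H_2^i(X))$. We also put
$$d(X)=d(H^n_2(X)(m)),\qquad \beta(X)=\sum_{j=0}^n(-1)^jb_{2j}.$$

None of these invariants changes under extension of the algebraically closed field $k$. We use the same formula to define $s$ for any graded isocrystal, and for varieties of odd dimension.

**Lemma 2.2.** *Let $H^0,\dots,H^{2n}$ be isocrystals with perfect pairings $H^i\times H^{2n-i}\to K(-n)$, symmetric for $i=n$. Then*
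$$s(H^*)\equiv4d(H^n(m))+c(H^*)\pmod 8,$$
*where*
$$c(H^*)=(-1)^m\operatorname{rk}H^n+2\sum_{i<n}(-1)^i(\operatorname{rk}H^i-2\deg H^i).$$

Proof. Since $n$ is even, $z(n-\lambda)=z(\lambda)$, and hence $z(H^{2n-i})=z(H^i)$. Also $z(H^n)=(-1)^mz(H^n(m))$. Now apply Lemmas 1.2 and 1.4b. ∎

**Proposition 2.3.** $s(X)\equiv\beta(X)+4d(X)\pmod 8$.

Proof. Hard Lefschetz and Poincaré duality give $\deg H^i_2(X)=ib_i/2$. (This is [KM] over finite fields, and ranks and degrees are constant in smooth projective families.) In particular $b_i$ is even for odd $i$. The term of $c$ with index $i<n$ is $2(-1)^i(1-i)b_i$. Modulo $8$ this is zero for odd $i$, and is $2(-1)^jb_{2j}$ for $i=2j$. So $c\equiv\beta(X)$. ∎

The name $s(X)$ is explained by Crew's formula ([C1]), which we will not need. It shows that the Hirzebruch signature $\sum_i\chi(X,\Omega^i)$ equals $s(X)+4\sum_{i,j}(-1)^jT^{ij}$, where the $T^{ij}$ are the domino numbers. For ordinary varieties the two signatures are therefore equal.

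## §3 Statement of the theorem.

**Theorem 3.1.** *Let $X$ be a smooth projective variety of pure even dimension over an algebraically closed field of characteristic $2$. For every prime $\ell$, including $\ell=2$,*
$$[T_\ell(X)]=s(X)\langle1\rangle=(\beta(X)+4d(X))\langle1\rangle$$
*in the Witt ring of $\mathbb Q_\ell$.*

The dimension of $T_2(X)$ is the multiplicity of the slope $m$ in $H^n_2(X)$. So, by (1.2), the Newton polygons of $X$ determine $H_2^n(X)$ together with its Frobenius and its cup product.

**Corollary 3.2.** *The crystalline discriminant is*
$$\delta(X)=(-1)^{mb_n+b_0+b_2+\dots+b_{n-2}}\quad\text{in }\mathbb Q_2^\times/\mathbb Q_2^{\times2}.$$

**Corollary 3.3.** *Let $X$ be smooth and projective of pure dimension $n=2m$ over a perfect field $F$ of characteristic $2$. The determinant of cup product on $H^n_{\rm crys}(X/W(F))[1/2]$ is, up to squares,*
$$(-1)^{mb_n+b_0+b_2+\dots+b_{n-2}}(1+4a)$$
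*for some $a\in W(F)$. For every odd $\ell$, the determinant of the Galois action on $H^n(X_{\bar F},\mathbb Q_\ell(m))$ is the character of the Artin–Schreier equation $y^2+y=\bar a$.*

**Corollary 3.4.** *Let $X$ be as in Theorem 3.1. Suppose that the space $A^m(X)$ of rational cycles of codimension $m$ modulo numerical equivalence has dimension $b_n$. Then the signature of its intersection form is congruent to $\beta(X)$ modulo $8$.*

The standard conjectures predict that this signature equals $\beta(X)$.

We define the *defect* of $X$ to be
$$\theta_\ell(X)=[T_\ell(X)]-s(X)\langle1\rangle.$$
It is additive for disjoint unions. We fix $\ell$, and omit it from the notation $\theta_\ell$ and $H^i_\ell$.

**Proposition 3.5.** *a) The defect vanishes for a point, for a smooth quadric of even dimension, and for the projectivization of a rank two vector bundle on a smooth projective variety of odd dimension.*

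*b) Let $n\ge2$. Blowing up a point does not change the defect. If $Z\subset X$ is smooth of codimension $2$, then $\theta(\mathrm{Bl}_ZX)=\theta(X)-\theta(Z)$.*

*c) Let $\psi:Y\to X$ be a finite purely inseparable map of degree $2$ between smooth connected projective varieties. If $s(X)$ is even, then $\theta(Y)=\langle2\rangle\theta(X)$.*

Proof. a) The case of a point is clear. For a quadric of dimension $2m$ we have $s=1+(-1)^m$. The two rulings are a basis of the middle cohomology, and their intersection form is $\langle1,1\rangle$ for even $m$ and hyperbolic for odd $m$.

For a $\mathbb P^1$-bundle over $Q$, the cohomology in degree $i$ is $H^i(Q)\oplus H^{i-2}(Q)(-1)$, so $s=0$. In degree $n$ the first summand is its own orthogonal complement, and Lemma 1.4c applies.

b) Blowing up a point, with exceptional divisor $G$, adds the classes $G,\dots,G^{n-1}$, and $G^n=-1$. So it adds $\langle-1\rangle$ to the form and $\sum_{j=1}^{n-1}(-1)^j=-1$ to $s$. Blowing up $Z$ adds $H^{i-2}(Z)(-1)$ to $H^i(X)$. This subtracts $s(Z)$ from $s(X)$. In the middle degree the new summand is orthogonal to the old one and carries the negative of the intersection form of $Z$.

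c) The relative Frobenius of $Y$ factors as $Y\to X\to Y^{(2)}$. Pull-back along a finite surjection of smooth projective varieties is injective, so comparing Betti numbers shows that $\psi^*$ is an isomorphism. It multiplies the form by $2$. Hence
$$\theta(Y)=\langle2\rangle\theta(X)+s(X)(\langle2\rangle-\langle1\rangle),$$
and the last term is zero by (1.1). ∎

## §4 The defect of a semistable degeneration.

### §4.1 Limit cohomology.

Let $\mathcal Y$ be projective and strictly semistable over $k[[t]]$, of relative dimension $n=2m$. Let $Y_0$ be its special fibre and $Y_C$ its geometric generic fibre, which we assume connected. Give $\mathcal Y$ and $W[[t]]$ the logarithmic structures defined by $t$.

We use the following facts. The logarithmic crystalline cohomology of $\mathcal Y$ over $W[[t]]$ is a perfect complex, compatible with derived base change ([Ka, §6]). Its linearized Frobenius becomes an isomorphism when $2$ is inverted ([HK, 2.24]).

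Let $E^i$ be its $i$-th cohomology group tensored with $R$. The map $\sigma$ is flat, so $\sigma^*E^i\cong E^i$. Lemma 1.5, applied to a generator of the Fitting ideal of the torsion of $E^i$, shows that $E^i$ is free. So the $E^i$ are $\varphi$-modules, and base change gives
$$E^i_\eta=H_2^i(Y_C),\qquad E_0^i=\text{the Hyodo–Kato cohomology of }Y_0.$$

Let $h\in E^2$ be the Chern class of an ample line bundle. Since $\varphi(h^n)=2^nh^n$, Lemma 1.5 shows that $h^n$ generates $E^{2n}$. Define $\operatorname{Tr}:E^{2n}\to R(-n)$ by sending $h^n$ to its degree on $Y_C$. This induces the usual trace on $E_\eta^{2n}$. The cup product pairings $E^i\times E^{2n-i}\to R(-n)$ have nonzero determinants, by Poincaré duality on $Y_C$. They are therefore perfect, again by Lemma 1.5.

Let $H^i_{\lim}$ denote $E^i_0$ if $\ell=2$, and $H^i_\ell(Y_C)$ if $\ell$ is odd.

**Proposition 4.1.** $\theta(Y_C)=[H^n_{\lim}(m)]-s(E_0^*)\langle1\rangle$. *In particular, if $\mathcal Y$ is smooth over $k[[t]]$, then $\theta(Y_C)=\theta(Y_0)$.*

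Proof. The integer $c$ of Lemma 2.2 is the same for $E_0^*$ and $E_\eta^*$. If $\ell=2$, the two sides are $w(E^n_\eta(m))-c\langle1\rangle$ and $w(E_0^n(m))-c\langle1\rangle$, which agree by Proposition 1.6. If $\ell$ is odd, both sides equal $[T_\ell(Y_C)]-c\langle1\rangle$, because $4\langle1\rangle=0$. ∎

### §4.2 Additivity.

In this subsection $k=\bar{\mathbb F}_2$ and $n\geq 2$.

**Definition 4.2.** A *simple degeneration* is a flat projective map from a smooth variety $\mathcal Y$ to a smooth connected curve $B$ with a point $0$, such that:

i) the fibres away from $0$ are smooth and connected of dimension $n$;

ii) $Y_0$ is a reduced divisor with strict normal crossings, and no three of its components meet.

Let $A$ be the disjoint union of the components $A_i$ of $Y_0$. Let $D$ be the disjoint union of the $A_i\cap A_j$ with $i<j$. For $\ell=2$, the symbol $H^*(Y_0)$ means rigid cohomology. All our data descend to a finite field, and we have the following known results.

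(A) There is an exact Mayer–Vietoris sequence
$$H^i(Y_0)\to H^i(A)\xrightarrow{\rho}H^i(D)\to H^{i+1}(Y_0),$$
where $\rho$ is the difference of the restriction maps ([Ts] for $\ell=2$).

(B) There is a Frobenius-equivariant weight spectral sequence converging to $H^*_{\lim}$, whose only nonzero initial terms are
$$E_1^{-1,q}=H^{q-2}(D)(-1),\qquad E_1^{0,q}=H^q(A),\qquad E_1^{1,q}=H^q(D)$$
([M] and [N] for $\ell=2$, [RZ] for odd $\ell$).

(C) The monodromy operator $N:H^i_{\lim}\to H^i_{\lim}(-1)$ is a nilpotent derivation for cup product. Its kernel is the image of the specialization map $\mathrm{sp}:H^i(Y_0)\to H^i_{\lim}$. This is the local invariant cycle theorem ([CT] for $\ell=2$, [D, 3.6.1] for odd $\ell$).

For $\ell=2$, the map $\mathrm{sp}$ is the natural map from convergent to logarithmic convergent cohomology, followed by the comparison isomorphism of [Sh]. For every $\ell$ it respects cup products and Chern classes of line bundles. By (B), $H^n_{\lim}$ has only the weights $n-1$, $n$ and $n+1$. Since $N$ lowers weights by two, $N^2=0$ on it.

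**Lemma 4.3.** *On $H^{2n}(Y_0)=\bigoplus_iH^{2n}(A_i)$, the map $\operatorname{Tr}\circ\,\mathrm{sp}$ is the sum of the traces of the $A_i$.*

Proof. The decomposition follows from (A). Write the map as $\sum c_i\operatorname{Tr}_{A_i}$. The line bundle $\mathcal O(A_j)$ is trivial on the generic fibre, so its Chern class in $H^2_{\lim}$ is zero. (For $\ell=2$ we use that $E^2$ injects into $E^2_\eta$.) Evaluating on $h^{n-1}c_1(\mathcal O(A_j))$ gives
$$\sum_{i\ne j}(c_i-c_j)\deg_h(A_i\cap A_j)=0\quad\text{for all }j.$$
These are the equations of the Laplacian of a connected graph with positive integer weights. Its kernel consists of the constant vectors, so the $c_i$ are equal. Evaluating on $h^n$ shows that they equal $1$. ∎

The next result is an analogue of Novikov additivity for the signature.

**Theorem 4.4.** *In a simple degeneration, every smooth closed fibre $Y$ satisfies $\theta(Y)=\sum_i\theta(A_i)$.*

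Proof. Apply Proposition 4.1 to the completions of $B$ at $0$ and at the point under $Y$. This gives
$$\theta(Y)=[H^n_{\lim}(m)]-s(E_0^*)\langle1\rangle.$$
By (B), $s(E_0^*)=s(A)-s(D)+s(D)=s(A)$. It remains to prove that $[H^n_{\lim}(m)]=[H^n(A)(m)]$. We drop the twist from the notation.

The operator $N$ is zero on the line $H_{\lim}^{2n}$, so it is skew-adjoint on $H^n_{\lim}$. Hence $(\ker N)^\perp=\operatorname{im}N\subset\ker N$, and Lemma 1.4c gives
$$[H^n_{\lim}]=[\ker N].$$

By (C) and (A), $H^n(Y_0)$ maps onto both $\ker N$ and $\ker\rho$. By Lemma 4.3, their forms pull back to the same form on $H^n(Y_0)$. Therefore
$$[\ker N]=[\ker\rho].$$

Finally, $(\ker\rho)^\perp$ is the image of the transpose $\rho^t:H^{n-2}(D)(-1)\to H^n(A)$, which is a difference of Gysin maps. The varieties $A_i\cap A_j$ are pairwise disjoint. So on each of them, $\rho\rho^t$ is multiplication by the sum of the first Chern classes of its normal bundles in $A_i$ and $A_j$. The product of these two bundles is the restriction of $\mathcal O(Y_0)$, which is trivial. Thus $\rho\rho^t=0$, and Lemma 1.4c gives $[\ker\rho]=[H^n(A)]$. ∎

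## §5 Two degenerations of a double cover.

Let $k=\bar{\mathbb F}_2$, let $X$ be connected of even dimension $n\ge2$, and let $L$ be very ample. The transition functions of $L^2$ are squares, so a section $g$ of $L^2$ has a differential $dg\in H^0(X,\Omega^1\otimes L^2)$. At a zero of $dg$ we can write, in local coordinates,
$$g=c+q(x_1,\dots,x_n)+(\text{terms of order at least }3).$$
We call the zero *nondegenerate* if the polar form of the quadratic form $q$ is nondegenerate.

**Lemma 5.1.** *There are $f\in H^0(X,L)$ and $g\in H^0(X,L^2)$ such that:*

*a) all the zeros of $dg$ are nondegenerate;*

*b) the divisors of $f$ and $g$ are smooth and meet transversally, in a subscheme $Z$;*

*c) $f$ does not vanish at any zero of $dg$.*

*The number $\nu$ of zeros of $dg$ is congruent to $s(X)$ modulo $2$.*

Proof. Sections of $L^2$ generate the $2$-jets at every point. Vanishing of $dg$ at a given point is a condition of codimension $n$. The polar form of $q$ is an arbitrary alternating form. Since $n$ is even, its degeneracy is one further condition. So a general $g$ satisfies a); compare [Ko]. Bertini's theorem gives b) and c) for general $g$ and $f$.

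The zeros of $dg$ are transversal, so
$$\nu=\deg c_n(\Omega^1\otimes L^2)\equiv\deg c_n(\Omega^1)=\sum_i(-1)^ib_i\pmod2 .$$
By Lemma 1.2, the last sum has the parity of $s(X)$. ∎

Let $y$ be the tautological section on the total space of $L$. For $\tau\in k$ consider the double cover of $X$
$$Y_\tau:\quad y^2+\tau fy=g.$$
It is connected, since $H^0(X,L^{-1})=0$. For $\tau\ne0$, a singular point satisfies
$$f=0,\qquad y^2=g,\qquad \tau y\,df=dg.$$
These equations define a scheme which is proper over the $\tau$-line and, by c), has empty fibre over $0$. So $Y_\tau$ is smooth for all but finitely many $\tau$.

### §5.1 The split degeneration.

**Proposition 5.2.** *For almost all $\tau$, $\ \theta(Y_\tau)=2\theta(X)-\theta(Z)$.*

Proof. Rescaling $y$ identifies $Y_\tau$ with the fibre at $t=\tau^{-2}$ of the family
$$y(y+f)=tg.$$
The fibre at $t=0$ consists of two copies of $X$ meeting along $f=0$. Near this fibre the family is strictly semistable, except along the copy of $Z$ given by $y=f=g=t=0$.

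There the functions $u=y$, $v=y+f$, $g$ and $t$ are part of a system of coordinates on the ambient space, and the equation is $uv=tg$. Blow up the subscheme $y=t=0$, which is a Cartier divisor away from $Z$. In the first chart $t=ut'$ and $v=t'g$, with coordinates $u,t',g$. In the second chart $u=tu'$ and $g=u'v$, with coordinates $t,u',v$.

After shrinking the base we obtain a simple degeneration whose components are $\mathrm{Bl}_ZX$ and $X$. Now apply Theorem 4.4 and Proposition 3.5b. ∎

### §5.2 The inseparable degeneration.

**Proposition 5.3.** *For almost all $\tau$, $\ \theta(Y_\tau)=\langle2\rangle\theta(X)$.*

Proof. The fibre $Y_0$, given by $y^2=g$, is singular exactly at the $\nu$ points over the zeros of $dg$. Near each of these zeros we trivialize $L$ by $f$. The equation of the family becomes $y^2+\tau y=g$. Let $c_1,\dots,c_\nu$ be the resulting critical values of $g$.

Choose a finite cover of the $\tau$-line by a smooth connected curve $B$ on which each equation $y^2+\tau y=c_j$ has a root $y_j$. Choose a point $0\in B$ above $\tau=0$, with uniformizer $\pi$. Write $\tau=\epsilon\pi^e$, where $\epsilon$ is a unit and $e\ge1$. Pull the family back to $B$ and put $u=y-y_j$. At the $j$-th singular point, the total space is formally the hypersurface
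$$u^2+\epsilon\pi^eu=q(x)+r,\qquad r\in(x_1,\dots,x_n)^3\,k[[\pi,x]]. \tag{5.1}$$
Since the polar form of $q$ is nondegenerate, the quadric $Q\subset\mathbb P^n$ given by $u^2=q(x)$ is smooth.

Blow up the origin of (5.1). The exceptional divisor $G\subset\mathbb P^{n+1}$ is defined by the quadratic part of the equation. There are two cases.

If $e=1$, then $G$ is the smooth quadric $u^2+\epsilon(0)\pi u=q(x)$. The blown-up total space is then smooth along $G$.

If $e>1$, then $G$ is the cone over $Q$ with vertex $(\pi:u:x)=(1:0:0)$. The total space is smooth along $G$ away from the vertex. At the vertex, the substitution $u=\pi u'$, $x=\pi x'$ gives an equation of the form (5.1) with $e-1$ in place of $e$.

In both cases the divisor of $\pi$ is $G$ plus the strict transform of the previous fibre. These two divisors meet scheme-theoretically in the hyperplane section $\pi=0$ of $G$, which is $Q$. So they are smooth and transversal along their intersection.

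After $e$ blow-ups over each singular point, and after shrinking $B$, we have a simple degeneration. One component of its special fibre is the blow-up $\tilde Y$ of $Y_0$ at its singular points. For each singular point there is also a chain of $e-1$ $\mathbb P^1$-bundles over $Q$, ending in a smooth quadric of dimension $n$. By Theorem 4.4 and Proposition 3.5a,
$$\theta(Y_\tau)=\theta(\tilde Y)$$
for almost all $\tau$.

Let $\tilde X$ be the blow-up of $X$ at the zeros of $dg$. The $x_i$ have no common zero on $Q$. So $\tilde Y\to X$ lifts to a map $\tilde Y\to\tilde X$, whose restriction to $Q$ is the finite projection $(u:x)\mapsto x$. This map is finite and purely inseparable of degree $2$. By Lemma 5.1, $s(\tilde X)=s(X)-\nu$ is even. Proposition 3.5, parts c) and b), now gives
$$\theta(\tilde Y)=\langle2\rangle\theta(\tilde X)=\langle2\rangle\theta(X).\qquad∎$$

## §6 Proof of the theorem and its corollaries.

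Proof of Theorem 3.1. By Proposition 2.3 it is enough to show that $\theta(X)=0$, and we may assume that $X$ is connected.

First let $k=\bar{\mathbb F}_2$. We use induction on $n$, the case $n=0$ being Proposition 3.5a. For $n\ge2$ we have $\theta(Z)=0$ by induction. Propositions 5.2 and 5.3, applied to the same $\tau$, give
$$2\theta(X)=\langle2\rangle\theta(X).$$
By (1.1) the left side equals $2\langle2\rangle\theta(X)$, so $\langle2\rangle\theta(X)=0$. Since $\langle2\rangle$ is a unit in the Witt ring, $\theta(X)=0$.

For general $k$, the variety $X$ comes from the generic fibre of a smooth projective family with geometrically connected fibres over a smooth connected $\bar{\mathbb F}_2$-variety $S$. We may assume $\dim S>0$. Choose a discrete valuation of the function field of $S$ centred at a closed point. Completing, and extending the residue field, gives a map $\operatorname{Spec}k'[[t]]\to S$ with $k'$ algebraically closed. By Proposition 4.1, $\theta(X)$ is the defect of the fibre over that closed point, which is zero. ∎

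Proof of Corollary 3.2. A form of dimension $r$ which is Witt equivalent to $s\langle1\rangle$ has determinant $(-1)^{(r-s)/2}$. By Theorem 3.1 and Lemma 1.4a,
$$\delta(X)=(-1)^{(b_n-\beta(X))/2}.$$
Poincaré duality gives $\beta(X)=(-1)^mb_n+2\sum_{j<m}(-1)^jb_{2j}$, and the formula follows. ∎

Proof of Corollary 3.3. Let $\delta=\pm1$ be the sign in Corollary 3.2. Let $e$ be a basis of the determinant of $H^n_{\rm crys}(X/W(F))[1/2](m)$, and put $\Delta=(e,e)$. Over $W(\bar F)[1/2]$ this line has a $\varphi$-invariant basis $e'$ with $(e',e')=\delta$, unique up to sign. So the Galois group of $F$ acts on $e'$ through a character $\chi$ with values $\pm1$.

Write $e=xe'$. Then $x^2=\delta\Delta$, and the Galois group acts on $x$ through $\chi$. Choose $a\in W(F)$ such that $\chi$ is the character of $y^2+y=\bar a$. If $\tilde y\in W(\bar F)$ solves $\tilde y^2+\tilde y=a$, then $1+2\tilde y$ also transforms by $\chi$, and its square is $1+4a$. Hence $\Delta=\delta(1+4a)$ up to squares in $W(F)[1/2]$.

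It remains to identify $\chi$ with the $\ell$-adic determinant. If $F$ has $2^r$ elements, the value of $\chi$ on geometric Frobenius is the determinant of the linear map $\varphi^r$. This agrees with the $\ell$-adic determinant by [KM].

In general, $X$ comes from a smooth projective family over a smooth connected $\mathbb F_2$-scheme $S$. The crystalline cohomology of the fibres forms a convergent $F$-isocrystal on $S$ ([O2, §3]). The determinant of its twist by $m$ is a unit-root isocrystal, so it corresponds to a character of $\pi_1(S)$ ([C2]), which induces $\chi$. By the case of finite fields and Chebotarev's theorem, this character is the $\ell$-adic determinant. ∎

Proof of Corollary 3.4. Choose $b_n$ cycles with invertible intersection matrix. Their classes are a basis of $H^n_\ell(X)(m)$ for every $\ell$, and for $\ell=2$ they are fixed by $\varphi$. Hence $T_\ell(X)\cong A^m(X)\otimes\mathbb Q_\ell$ and $d(X)=0$.

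By Theorem 3.1, the rational Witt class $[A^m(X)]-\beta(X)\langle1\rangle$ vanishes over every $\mathbb Q_\ell$. So it has even rank and trivial signed discriminant, and its Clifford invariant vanishes at every finite place. By Hilbert reciprocity, that invariant also vanishes at the real place. A real form with these properties has signature divisible by $8$. ∎

## §7 The case of small dimension.

We begin with $n=0$. Then $X$ is the spectrum of an étale $F$-algebra, and its crystalline cohomology is the étale lifting of that algebra with its trace form. Corollary 3.3 says that the discriminant is $1+4a$ up to squares, and that $\bar a$ gives the sign of the Galois action on the geometric points. This is Stickelberger's theorem at the prime $2$.

The same rule gives the sign of the functional equation in every even dimension. Let $F=\mathbb F_q$, and let $\chi$ now denote the Euler characteristic of $X$. Poincaré duality gives
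$$Z(X,q^{-n}T^{-1})=\varepsilon\,q^{m\chi}T^\chi Z(X,T),$$
where $\varepsilon$ is $(-1)^{b_n}$ times the determinant of Frobenius on $H^n(X_{\bar F},\mathbb Q_\ell(m))$. Thus
$$\varepsilon=(-1)^{b_n+\operatorname{Tr}_{\mathbb F_q/\mathbb F_2}(\bar a)}.$$

Next let $n=2$. Here $s(X)=2-b_2+4d(X)$ and $\delta(X)=(-1)^{b_2-1}$. For a K3 surface of finite height, $s(X)=-16$, so $T_2(X)$ is hyperbolic.

For the square of a supersingular elliptic curve, $s(X)=-4$. The rational Néron–Severi group is the sum of a hyperbolic plane and $-2$ times the norm form of the quaternion algebra $(-1,-1)$. Its class is $4\langle-2\rangle=-4\langle1\rangle$, as the theorem requires. In odd characteristic $p$, the corresponding norm form is anisotropic over $\mathbb Q_p$, while $4\langle1\rangle=0$ there. So the crystalline formula of Theorem 3.1 is particular to the prime $2$.

Finally let $n=4$.

**Corollary 7.1.** *Let $X$ be a smooth connected projective fourfold over an algebraically closed field of characteristic $2$, with ample class $h$. Suppose that $\dim A^1(X)=b_2$ and $\dim A^2(X)=b_4$. On the orthogonal complement of $hA^1(X)$ in $A^2(X)$, the number of negative eigenvalues of the intersection form is divisible by $4$. In particular, the form there is positive definite if $b_4-b_2\le3$.*

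Proof. By the Hodge index theorem, $hA^1(X)$ is nondegenerate of signature $2-b_2$. We have $\beta(X)=2-2b_2+b_4$. By Corollary 3.4, the signature of the complement is congruent modulo $8$ to its dimension $b_4-b_2$. ∎

## Appendix: Specialization of orthogonal isocrystals.

We prove Proposition 1.6. Let $M$ be an orthogonal isocrystal of even rank. The Brauer group of $K$ is zero, so the Clifford algebra $\mathrm{Cl}(M)$ is $\operatorname{End}(S)$ for a $K$-space $S$. By the Skolem–Noether theorem, its Frobenius comes from a structure of isocrystal on $S$, unique up to a scalar. So
$$\kappa(M)=\deg S/\operatorname{rk}S\in\mathbb Q/\mathbb Z$$
is well defined.

**Lemma A.1.** $\kappa(M)=\operatorname{inv}\mathrm{Cl}(T(M))+d(M)/2$, *where $\operatorname{inv}$ is the invariant of a central simple $\mathbb Q_2$-algebra.*

Proof. Use the decomposition (1.2), and write $\mathrm{Cl}(T(M))\otimes K=\operatorname{End}(S')$. Since $\operatorname{End}(S')$ has slope zero, $S'$ has a single slope. Its endomorphism algebra as an isocrystal is $\mathrm{Cl}(T(M))$. By the Dieudonné–Manin theorem, the slope is congruent modulo $\mathbb Z$ to $\pm\operatorname{inv}\mathrm{Cl}(T(M))$. The sign is irrelevant, because this invariant is killed by $2$.

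We may take $S=\Lambda^*P\otimes S'$. Here $P\oplus P^\vee$ acts on the first factor by exterior products and contractions. An element $v\in T(M)$ acts as the tensor product of the parity operator with $v$. The average slope of $\Lambda^*P$ is $(\deg P)/2$, and the lemma follows. ∎

Let $E$ be as in Proposition 1.6. Adding a copy of $\langle1\rangle$ with trivial Frobenius if necessary, we may assume that its rank is even.

**Lemma A.2.** $\delta(E_0)=\delta(E_\eta)$.

Proof. Since $\varphi$ preserves a perfect form, it acts on a basis of $\det E$ by an element $u\in W[[t]]^\times$. We solve $\sigma(x)u=x$ in $W[[t]]^\times$ by successive approximation. Modulo $2$ we take $x=u^{-1}$. Each later step is an Artin–Schreier equation, which is solvable in $k[[t]]$. So $\det E$ has a $\varphi$-invariant basis $e$. The element $(e,e)$ lies in $R^{\sigma=1}=\mathbb Q_2$ and represents both discriminants. ∎

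Let $\mathcal O\subset K[[t]]$ be the ring of series converging on the open unit disc. The next lemma is Dwork's trick.

**Lemma A.3.** *There is a $\varphi$-equivariant isometry $E_0\otimes_K\mathcal O\cong E\otimes_R\mathcal O$.*

Proof. Let $\Phi$ be the matrix of $\varphi$ and $\Gamma$ the Gram matrix, with values $\Phi_0$ and $\Gamma_0$ at $t=0$. The equation $U=\Phi\,\sigma(U)\,\Phi_0^{-1}$ has a unique solution over $K[[t]]$ with $U\equiv1\pmod t$. It is given by
$$U\equiv\Phi\,\sigma(\Phi)\cdots\sigma^{j-1}(\Phi)\,\bigl(\Phi_0\,\sigma(\Phi_0)\cdots\sigma^{j-1}(\Phi_0)\bigr)^{-1}\pmod{t^{2^j}}.$$
The entries of $\Phi$ and $\Phi^{-1}$ have bounded denominators. So there is a constant $b$ such that the coefficients of $U$ and $U^{-1}$ in degrees below $2^j$ have valuation at least $-bj$. Hence $U$ is invertible over $\mathcal O$.

The matrix $\Gamma'=U^t\Gamma U-\Gamma_0$ vanishes at $t=0$ and satisfies $\Phi_0^t\Gamma'\Phi_0=\sigma(\Gamma')$. Since $\sigma$ doubles the order of vanishing, $\Gamma'=0$. ∎

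**Lemma A.4.** $\kappa(E_0)=\kappa(E_\eta)$.

Proof. Let $\mathcal R$ be the extended Robba ring of $C$, and let $\mathcal R^b$ be its bounded subring. We use the following facts from [Ke, §2]. The ring $\mathcal R^b$ is a henselian discretely valued field with completion $W(C)[1/2]$. The ring $\mathcal R$ is a Bézout domain, and its units are the nonzero elements of $\mathcal R^b$. The map $\sigma$ is bijective on both rings and preserves the valuation $v$ of $\mathcal R^b$. The substitution $t\mapsto[t]$ maps $R$ into $\mathcal R^b$ and $\mathcal O$ into $\mathcal R$.

The field $\mathcal R^b$ has characteristic zero and algebraically closed residue field, so its Brauer group is zero. Hence we can identify
$$\mathrm{Cl}(E)\otimes\mathcal R^b=\mathrm M_r(\mathcal R^b),\qquad\mathrm{Cl}(E_0)=\mathrm M_r(K).$$
The Frobenius maps are $x\mapsto J\sigma(x)J^{-1}$ and $x\mapsto J_0\sigma(x)J_0^{-1}$ for invertible matrices $J$ and $J_0$. By definition,
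$$\kappa(E_\eta)=v(\det J)/r,\qquad\kappa(E_0)=v(\det J_0)/r.$$

Lemma A.3 gives a Frobenius-equivariant isomorphism of the two algebras over $\mathcal R$. Since $\operatorname{Pic}\mathcal R=0$, it is conjugation by some $\Psi\in\mathrm{GL}_r(\mathcal R)$. Equivariance means that $\Psi J=uJ_0\,\sigma(\Psi)$ for a unit $u$ of $\mathcal R$. Both $u$ and $\det\Psi$ lie in $\mathcal R^b$. Taking valuations of determinants gives $v(\det J)=rv(u)+v(\det J_0)$. ∎

Proof of Proposition 1.6. The spaces $T(E_0)$ and $T(E_\eta)$ have even dimension. By Lemmas 1.4a and A.2 they have the same signed discriminant. So their difference lies in the square of the fundamental ideal of the Witt ring of $\mathbb Q_2$.

This ideal is $\{0,4\langle1\rangle\}$, and adding $4\langle1\rangle$ to a form of even dimension changes the invariant of its Clifford algebra by $1/2$ ([La, Chs. V, VI]). By Lemmas A.1 and A.4, the difference is therefore nonzero exactly when $d(E_0)-d(E_\eta)$ is odd. This says that $w(E_0)=w(E_\eta)$. ∎
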